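\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bfa}{\boldsymbol a}
\newcommand{\bfx}{\boldsymbol x}
\newcommand{\bfy}{\boldsymbol y}
\newcommand{\bfz}{\boldsymbol z}
\newcommand{\ud}{\,{\rm d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\proof}{\noindent{\it Proof.\ }}
\newcommand{\halmos}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}

\title{A Liouville theorem for infinitely many non-colliding Brownian particles.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a random family of disjoint curves, defined for all times, which behave locally as Brownian motions conditioned not to collide. Neither a top curve nor any invariance is assumed. We prove that if, for each $T$, the number of curves meeting $[-T,T]\times[-R,R]$ is $o(R^{4/3})$, then the family is a mixture of extended sine processes. Thus the particles have constant density and one common drift. The growth $R^{4/3}$ is that of the Pearcey process. We also prove that $n$ particles with arbitrary starting points and arbitrary increasing drifts, conditioned never to collide, have sine statistics at time $t$ wherever their density is much larger than $n^{1/4}t^{-1/2}$. This threshold is optimal.
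\end{abstract}

\section{Introduction and results}

Let $X^1_t,\ldots,X^n_t$ be independent standard Brownian motions with drifts $\bfa=(a_1,\ldots,a_n)$, started from a point $\bfx$ of $W=\{\bfy:y_1<\ldots<y_n\}$, and let $\tau$ be the time of their first collision. The tail of $\tau$ can be studied by the determinantal formula of Karlin and McGregor \cite{KM}. Grabiner \cite{Gr} found its asymptotics for equal drifts. For $\bfa\in W$, Biane, Bougerol and O'Connell \cite{BBO} showed that
\begin{equation}\label{bbo}
\Prob_{\bfx}(\tau=\infty)=e^{-\langle\bfa,\bfx\rangle}\det[e^{a_ix_j}].
\end{equation}
Pucha\l a and Rolski \cite{PR} treated every drift vector. In their answer the particles split into groups, and each group has a common speed.

Conditioned particles have the \emph{Brownian Gibbs property}: given everything else, finitely many of them move during a bounded time interval as Brownian bridges which avoid each other and the remaining particles. This property makes sense for infinitely many particles and for all $t\in\bbR$. So one can ask in which ways infinitely many Brownian particles can avoid collisions forever.

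For families with a top curve, the basic example is the Airy line ensemble of Corwin and Hammond \cite{CH}. Aggarwal and Huang \cite{AH} proved that, up to affine shifts, it is the only one whose top curve is close to a given parabola. Dimitrov \cite{Di} constructed examples with different drifts.

For families which are infinite in both directions, the basic example is Dyson's model in equilibrium, or the \emph{extended sine process}; see Spohn \cite{Sp} and Katori and Tanemura \cite{KT}. With density $\rho$ and drift $a$, it is determinantal with the kernel
\begin{equation}\label{sine}
K_{\rho,a}(s,x;t,y)=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}
e^{-(t-s)\xi^2/2+i\xi(y-x-a(t-s))}\ud\xi-\mathbf 1_{s<t}\,p_{t-s}(x+a(t-s),y),
\end{equation}
where $p_t(x,y)=(2\pi t)^{-1/2}e^{-(x-y)^2/2t}$. The characterizations of its lattice analogues use more information than a bound on the density. Sheffield \cite{Sh} assumes invariance under a two-dimensional group of translations. Aggarwal \cite{Ag} identifies local limits of lozenge tilings with the help of a limit shape. For Brownian particles there is the further difficulty that neither the density nor the velocities are bounded a priori.

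In this paper we characterize \eqref{sine} by a growth bound alone. Let $N_T(R)$ be the number of curves which meet $[-T,T]\times[-R,R]$. We show that if, almost surely,
\begin{equation}\label{growth}
N_T(R)=o(R^{4/3})\quad\text{as }R\to\infty,\quad\text{for every }T,
\end{equation}
then a family with the Gibbs property is a mixture of the processes \eqref{sine}. No uniformity in $T$ is needed, and nothing is assumed about velocities or about the existence of a density. The Pearcey process \cite{BH,TW} has of order $R^{4/3}$ particles in $[-R,R]$.

The same exponent gives an optimal condition for sine statistics in the finite system \eqref{bbo}, with no assumption on $\bfx,\bfa\in W$. For equal drifts the conditioned system is the deformed Gaussian Unitary Ensemble (GUE). Its bulk universality was proved, under assumptions on the starting points, by Johansson \cite{Jo}, Shcherbina \cite{Shc}, and Claeys, Neuschel and Venker \cite{CNV}, among others.

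Section \ref{s.formula} collects formulas for finite systems. In Section \ref{s.cuts} we introduce cuts, and use them to approximate the infinite family by finite systems without barriers. The theorems are stated in Section \ref{s.main}. Section \ref{s.aux} contains two estimates of correlation kernels, and Section \ref{s.proof} completes the proofs.

\section{Formulas for finite systems.}\label{s.formula}

For $\bfx,\bfy\in W$, the \emph{free system} on $[-T,T]$ consists of $n$ Brownian bridges from $x_i$ to $y_i$, conditioned not to collide. We may also condition them to stay above a continuous \emph{floor} and below a continuous \emph{ceiling}. Raising the endpoints, the floor or the ceiling raises the whole system stochastically \cite[Lemmas 2.6, 2.7]{CH}. We call this \emph{monotonicity}.

Let $V_M$ be the highest of $M$ non-colliding Brownian excursions on an interval, and let $d(t)$ be the distance from $t$ to the ends of the interval. The process $V_M$ is the operator norm of a Brownian bridge in the real antisymmetric matrices of size $2M+1$; see \cite{Gr,KT4}. The usual norm bound and Gaussian concentration give
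\begin{equation}\label{norm}
\Prob\Big(\sup_{d(t)\le s}V_M(t)>C\sqrt s\,(\sqrt M+\lambda)\Big)\le 2e^{-\lambda^2}.
\end{equation}
Brownian bridges are invariant under adding affine functions, so monotonicity gives the next lemma. We also use it upside down.

\begin{Lemma}\label{l.barrier}
Suppose that at most $M$ non-colliding bridges have their endpoints and their floor below an affine function $\ell$. Then, for any ceiling, the top bridge is stochastically below $\ell+V_M$.
\end{Lemma}

Put $\mathsf M=[p_{2T}(x_i,y_j)]$. By the Eynard--Mehta theorem \cite{EM}, the free system is determinantal with the kernel
\begin{equation}\label{EM}
\begin{split}
K(s,x;t,y)&=\tilde K(s,x;t,y)-\mathbf 1_{s<t}\,p_{t-s}(x,y),\\
\tilde K(s,x;t,y)&=\sum_{i,j}p_{T-s}(x,y_j)(\mathsf M^{-1})_{ji}\,p_{T+t}(x_i,y).
\end{split}
\end{equation}
Clearly
\begin{equation}\label{heat}
\partial_t\tilde K=\tfrac12\partial_y^2\tilde K,\qquad
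\partial_s\tilde K=-\tfrac12\partial_x^2\tilde K.
\end{equation}
By the Karlin--McGregor formula, the positions at time $t$ have a density of the form
\begin{equation}\label{slice}
\text{const}\cdot e^{-|\bfz|^2/2S}\det[e^{b_iz_j}]\det[e^{c_iz_j}],
\qquad \boldsymbol b,\boldsymbol c\in W,
\end{equation}
with $S=(T^2-t^2)/2T$. By \eqref{bbo}, particles with drifts $\bfa\in W$ conditioned on $\tau=\infty$ also have such a density at time $t$, with $S=t$.

We write $N(I)$ for the number of particles in $I$, and $\Xi$ for a GUE matrix with $\Exp|\Xi_{ij}|^2=1$.

\begin{Prop}\label{p.slice}
A point process with density \eqref{slice} has the following properties.
\begin{enumerate}
\item[(i)] It is the spectrum of $A+\sqrt S\,\Xi$ for a random Hermitian matrix $A$ independent of $\Xi$.
\item[(ii)] For each bounded interval $I$, $N(I)$ is distributed as a sum of independent Bernoulli variables.
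\end{enumerate}
\end{Prop}

\proof
(i) By the Harish-Chandra--Itzykson--Zuber formula, \eqref{slice} is the eigenvalue density of a Hermitian matrix $H$ whose density is proportional to
$$e^{-\tr H^2/2S}\iint e^{\tr H(U\,{\rm diag}(\boldsymbol b)\,U^*+U'{\rm diag}(\boldsymbol c)\,U'^*)}\ud U\ud U'.$$
This is a mixture of Gaussian laws, each with the covariance of $\sqrt S\,\Xi$.

(ii) Write the density as $\det[\phi_i(z_j)]\det[\psi_i(z_j)]$, with both factors positive on $W$. Let $B_{ij}=\int_{I^c}\phi_i\psi_j$. By Andr\'eief's identity, $\det B>0$ and $\Exp\zeta^{N(I)}$ is proportional to $\det(1+\zeta\mathcal L)_{L^2(I)}$, where $\mathcal L(x,y)=\sum\psi_j(x)(B^{-1})_{ji}\phi_i(y)$. For increasing $l$-tuples $\bfx,\bfy$ in $I$, $l\le n$,
$$\det[\mathcal L(x_i,y_j)]=\frac1{(n-l)!\det B}\int_{(I^c)^{n-l}}\det\psi(\bfx,\bfz)\det\phi(\bfy,\bfz)\ud\bfz\ge0,$$
because the same permutation orders $(\bfx,\bfz)$ and $(\bfy,\bfz)$. Thus $\mathcal L$ is totally nonnegative, and its eigenvalues are nonnegative by the Gantmacher--Krein theorem.
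\halmos

By (ii), $\Var N(I)\le\Exp N(I)$, and a tight family of such counts has bounded moments of all orders.

\section{Cuts of a Gibbs ensemble.}\label{s.cuts}

An \emph{ensemble} $L$ is a random set of continuous functions $\bbR\to\bbR$ with disjoint graphs, only finitely many of which meet any compact set. It is a \emph{Gibbs ensemble} if the following holds for all $s<t$ and $R$. Condition on everything except the pieces over $(s,t)$ of the curves passing through $\{s\}\times[-R,R]$. Then these pieces are independent Brownian bridges conditioned to avoid each other and the remaining curves. Labelled ensembles with the Gibbs property of \cite{CH} satisfy this condition, provided they are locally finite.

Let $\mathcal F_T$ be the $\sigma$-field of events which are not affected by changing finitely many curves over $(-T,T)$, and let $\mathcal T=\bigcap_T\mathcal F_T$. The conditional laws $\Prob(\cdot\,|\mathcal T)$ are again Gibbs. \emph{Local convergence} means convergence in law of the counting measures of the particles, in the vague topology and uniformly on bounded time intervals.

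\begin{Prop}\label{p.free}
Let $L$ be a Gibbs ensemble satisfying \eqref{growth}. Almost every $\mu=\Prob(\cdot\,|\mathcal T)$ is the local limit of free systems on $[-T_j,T_j]$, $T_j\to\infty$, whose laws $\Prob_j$ satisfy, for all $b,\eta>0$,
\begin{equation}\label{unif}
\lim_{R_0\to\infty}\limsup_{j\to\infty}\Prob_j\big(N_b(R)>\eta R^{4/3}\text{ for some }R\ge R_0\big)=0.
\end{equation}
\end{Prop}

The Gibbs property by itself gives only finite systems with a floor and a ceiling. We remove these by squeezing the system between two free ones. Comparison of this general kind is also central in \cite{Ag,AH}. Three lemmas are needed.

Fix $T$; constants in this section may depend on it. Label the curves increasingly by integers, using their positions at time $-4T$. We treat the case in which all integers occur. If there is a last curve on one side, it serves as the cut on that side, nothing has to be modified there, and the missing curves count as $\pm\infty$. Condition \eqref{growth} implies
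\begin{equation}\label{depth}
k^{-3/4}\min_{|t|\le4T}L_k(t)\to\infty,\qquad k^{-3/4}\max_{|t|\le4T}L_{-k}(t)\to-\infty .
\end{equation}
Let $\theta=0.55$. We call $k\ge1$ an \emph{upper cut} if, with $m=\lceil k^{0.6}\rceil$, there is an affine function $\ell$ such that
\begin{equation}\label{cut}
\begin{array}{ll}
L_{k+1}\ge\ell-m^\theta/4&\text{on }[-T,T],\\[1mm]
L_k\le\ell+m^\theta/4,\qquad L_{k+1-j}\le\ell-j^\theta\ \ (j\ge m)\qquad&\text{at the times }\pm T.
\end{array}
\end{equation}
Lower cuts are defined by reflection.

\begin{Lemma}\label{l.cuts}
There is a sequence $k_j\uparrow\infty$, determined by the curves outside $(-T,T)$, such that almost surely all but finitely many $k_j$ are upper cuts.
\end{Lemma}

\proof
\emph{Step 1.} Almost surely, for large $k$,
\begin{equation}\label{harnack}
\max_{|t|\le2T}L_k(t)\le4\min_{|t|\le2T}L_k(t).
\end{equation}
Indeed, take the chord of $L_k$ over $[-4T,4T]$, let $h$ be its value at $0$, and let $J=\lceil h^{4/3}\rceil$. By \eqref{depth}, for large $k$ we have $J>k$, and the chord lies between $L_{-k}\le0$ and $L_J\ge2h$. Apply Lemma \ref{l.barrier} on both sides of $L_k$. By \eqref{norm} and the Borel--Cantelli lemma, $L_k$ is eventually within $h^{0.9}$ of its chord. On $[-2T,2T]$ the chord lies in $[h/2,3h/2]$, which gives \eqref{harnack}.

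\emph{Step 2.} Let $\ell_i$ be the chord of $L_i$ over $[-2T,2T]$ and $s_i=\ell_i(0)$. Let $\ell^s$ be the convex combination of two consecutive chords for which $\ell^s(0)=s$. Put $n(D)=\#\{i\ge0:s_i\le D\}$, which is $o(D^{4/3})$. There are infinitely many powers $D$ of $24$ with $n:=n(24D)\le24^2n(D)$. Take such a $D$, large, and put $\varrho=n/D\le n^{1/4}$. By the Hardy--Littlewood maximal inequality there is $s\in[D,2D]$ with
$$\#\{0\le i<n:|s_i-s|\le r\}\le C\varrho r\quad\text{for all }r>0.$$
Let $\ell=\ell^s$, and let $k$ be the last index with $s_k<s$. Then $cn\le k<n$, and $\ell\ge0$ on $[-2T,2T]$. These indices $k$ form our sequence.

\emph{Step 3.} On the two sides of $\ell$ define, respectively,
$$
\begin{array}{lll}
Y_j=L_{k+j}-\ell,\quad& e_j=\ell^{\min(s_{k+j},3D)}-\ell,\quad&1\le j\le J=n-k,\\[1mm]
Y_j=\ell-L_{k+1-j},\quad& e_j=\ell-\ell_{\max(k+1-j,0)},\quad&1\le j\le J=2k+1.
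\end{array}
$$
In both cases the $e_j$ are affine, nonnegative on $[-2T,2T]$, and nondecreasing in $j$. We have $Y_j\ge e_j$ at the times $\pm2T$. Also $e_j(0)\ge cj/\varrho$, so that $e_j(t)\ge cj\,d(t)/\varrho$. Finally, for large $D$ we have $Y_J\ge e_J$ on the whole interval. In the first case this holds because $L_n\ge6D\ge\ell^{3D}$ by \eqref{harnack}, and in the second it follows from \eqref{depth}.

Let $\Lambda=D^{0.01}$ and $M\le J$. Use \eqref{norm} with dyadic $s\ge D^{-2}$. Outside an event of probability $D^{-2}$ we have, for all $t$,
$$V_M(t)\le1+\Lambda\sqrt{Md(t)}\le1+\Lambda^{-1}e_M(t)+C\Lambda^3\varrho .$$
Suppose that $Y_{\min(2M,J)}\ge\kappa e_M-w$, with $0\le\kappa\le1$ and $w\ge0$. Apply Lemma \ref{l.barrier} to the curves $M\le j<\min(2M,J)$. Outside an event of probability $D^{-2}$,
$$Y_M\ge(\kappa-\Lambda^{-1})e_M-w-1-C\Lambda^3\varrho .$$
We descend through the $O(\log D)$ dyadic values of $M$ and use the Borel--Cantelli lemma. For all large $D$ of Step 2, on both sides,
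\begin{equation}\label{regular}
Y_j\ge cj/\varrho-\Lambda^4(1+\varrho)\quad\text{on }[-T,T],\quad1\le j\le J.
\end{equation}

\emph{Step 4.} If $\varrho\le\Lambda^{-5}$, the right side of \eqref{regular} exceeds $j$. Otherwise $n\ge D^{0.95}$, and it is at least $cjn^{-1/4}-n^{0.3}$. In either case it exceeds $-m^\theta/4$ for all $j$, and exceeds $j^\theta$ for $j\ge m$. For $j>2k+1$ the last inequality of \eqref{cut} follows from \eqref{depth} and $\ell\ge0$.
\halmos

\begin{Lemma}\label{l.stable}
Suppose that in a free system the $j$-th curve from the top has both endpoints below $\ell-\max(j,m)^\theta$, for every $j$, where $\ell$ is affine. Then the top curve stays below $\ell-m^\theta/2$ with probability tending to $1$ as $m\to\infty$, uniformly in the system.
\end{Lemma}

\proof
Let block $0$ consist of the curves $j<2m$, and block $i\ge1$ of the curves $2^im\le j<2^{i+1}m$. Suppose that block $i+1$ stays below $\ell-(2^im)^\theta$. Then, by Lemma \ref{l.barrier}, \eqref{norm} and $\theta>1/2$, block $i$ stays below $\ell-(2^{i-1}m)^\theta$ except with probability $2\exp(-c(2^im)^{2\theta})$. Sum over $i$.
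\halmos

The next lemma uses a coupling of Langevin equations, in the manner of Funaki and Spohn \cite{FS}. What matters for us is that its right side is linear in the displacement.

\begin{Lemma}\label{l.energy}
Two free systems $X,X'$ of $n$ curves, with endpoints $\bfx\ge\bfx'$ and $\bfy\ge\bfy'$, can be coupled so that $\delta_i=X_i-X'_i\ge0$ and
$$\Exp\sum_i\int_{-T}^T(T^2-t^2)\,|\partial_t(\delta_i\wedge1)|^2\ud t\le CT\sum_i(x_i-x_i'+y_i-y_i').$$
\end{Lemma}

\proof
Replace time by a grid of mesh $\epsilon$, the bridges by Gaussian walk bridges, and the ordering constraint by the convex energy $\lambda\sum_{i,t}(X_i(t)-X_{i+1}(t))_+^2$. Run the Langevin diffusions of the two resulting laws with the same noise, in their joint stationary state. The difference satisfies
$$\dot\delta_i(t)=\epsilon^{-1}\Delta\delta_i(t)+\sum_{i'=i\pm1}c_{ii'}(t)\big(\delta_{i'}(t)-\delta_i(t)\big),$$
where $\Delta$ is the second difference in $t$, and the random coefficients satisfy $c_{ii'}=c_{i'i}\ge0$. By the maximum principle $\delta\ge0$.

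Let $\Psi(r)=\sqrt{1+r^2}-1$. For $r,r'\ge0$ we have $0\le\Psi(r)\le r$ and
$$\Psi'(r)(r'-r)\le\Psi(r')-\Psi(r)-c\,(r'\wedge1-r\wedge1)^2.$$
Let $q(t)=T^2-t^2$. The derivative of $\sum_{i,t}q(t)\Psi(\delta_i(t))$ has mean zero, and the terms with $c_{ii'}$ contribute a nonpositive amount to it. Hence
$$\frac c\epsilon\,\Exp\sum_{i,t}\big(q(t)+q(t+\epsilon)\big)\big(\delta_i(t+\epsilon)\wedge1-\delta_i(t)\wedge1\big)^2
\le\frac1\epsilon\,\Exp\sum_{i,t}q(t)\Delta\Psi(\delta_i)(t).$$
Since $\Delta q\le0$ and $q(\pm T)=0$, summation by parts bounds the right side by $2T\sum_i(\delta_i(-T)+\delta_i(T))$. Let $\lambda\to\infty$ and then $\epsilon\to0$. The marginals, interpolated linearly, converge to the free systems. The weighted Dirichlet integral is lower semicontinuous, so any limit of the couplings will do.
\halmos

\noindent{\it Proof of} Proposition \ref{p.free}.
Take the blocks of curves between the $j$-th lower and the $j$-th upper index given by Lemma \ref{l.cuts}. Let $Z$ have the conditional law of such a block on $[-T,T]$, given everything else. By the backward martingale theorem these laws converge almost surely to $\Prob_T=\Prob(\cdot\,|\mathcal F_T)$. Let $X$ be the free system with the same endpoints as $Z$.

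Let $k,m,\ell$ belong to the upper cut. Lower to $\ell-m^\theta$ every endpoint lying above this line, and separate ties by arbitrarily small amounts. Call the resulting free system $X'$. By \eqref{cut}, the total displacement is at most $Cm^{1+\theta}\le Ck^{0.93}$. By Lemma \ref{l.stable}, $X'$ stays below the ceiling $L_{k+1}$ with probability tending to $1$. So monotonicity gives a coupling in which $X'\le Z$ with probability tending to $1$.

Next couple $X$ and $X'$ by Lemma \ref{l.energy}. For some $i\in[k/4,k/2]$,
\begin{equation}\label{oneline}
\Exp\int_{-T}^T(T^2-t^2)|\partial_t(\delta_i\wedge1)|^2\ud t\le Ck^{-0.07}.
\end{equation}
The curves $X_i$ and $X_i'$ have the same chord, and this chord is positive. By \eqref{depth} and Lemma \ref{l.stable}, applied to the curves with labels at most $-k$, we have $X_{-k}\le0$ with probability tending to $1$. On this event Lemma \ref{l.barrier} bounds $X_i$ from above by the chord plus $V_{2k}$. The same lemma bounds $X'_i$ from below by the chord minus $V_k$. Thus $\sup_{d(t)\le k^{-2}}\delta_i(t)\to0$ in probability. By \eqref{oneline} and the Cauchy--Schwarz inequality, the oscillation of $\delta_i\wedge1$ on $\{d(t)\ge k^{-2}\}$ has second moment at most $Ck^{-0.07}\log k$. Hence $\sup_t\delta_i(t)\to0$ in probability.

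Given $X_i$ and $X'_i$, the curves below them have equal endpoints and nearly equal ceilings. Use monotonicity once more. For each $\epsilon>0$ we get a coupling in which, with probability tending to $1$, $X_l\le Z_l+\epsilon$ for all $l\le k/4$. The lower cut $-k'$ gives in the same way a copy $Z'$ of $Z$ with $X_l\ge Z'_l-\epsilon$ for all $l\ge-k'/4$. In any joint limit $Z'\le Z$. Their laws are equal, so $Z'=Z$ in the limit. Therefore $X$ converges locally to $\Prob_T$ on $[-T,T]$.

Fix $b\le T$, and put $\Theta(R_0)=\sup_{R\ge R_0}N_b(R)R^{-4/3}$. The two couplings bound the number of curves of $X$ meeting $[-b,b]\times[-R,R]$ by
$$\#\{l\ge0:\min Z'_l\le R+1\}+\#\{l<0:\max Z_l\ge-R-1\}.$$
By \eqref{depth} this controls the range $R\ge R_1$, when $R_1$ is large. In the range $R_0\le R\le R_1$ we use local convergence. So the upper limit of the probability that $\Theta(R_0)>\eta$ for $X$ is at most $\Prob_T(\Theta(R_0)\ge\eta/2)$.

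Finally let $T\to\infty$ along the integers. Almost surely $\Prob_T\to\mu$, both locally and on each of countably many given events. Since $\mu$ satisfies \eqref{growth}, a diagonal sequence has the required properties.
\halmos

\section{The theorems and examples.}\label{s.main}

By the \emph{sine process of density $\rho$} we mean the determinantal process on $\bbR$ with the kernel $\sigma_\rho(y-x)$, where $\sigma_\rho(z)=\sin(\pi\rho z)/\pi z$. For $\rho=0$ it is empty.

\begin{Th}\label{t.main}
Let $L$ be a Gibbs ensemble such that, almost surely, $N_T(R)=o(R^{4/3})$ as $R\to\infty$, for every $T$. Then there are $\mathcal T$-measurable random variables $\rho\ge0$ and $a\in\bbR$ such that, given $\mathcal T$, the ensemble is determinantal with the kernel $K_{\rho,a}$ of \eqref{sine}.
\end{Th}

In the second theorem all the data may depend on $n$ in any way.

\begin{Th}\label{t.finite}
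Let $n$ Brownian particles start from $\bfx\in W$ with drifts $\bfa\in W$, and condition on $\tau=\infty$. Let $\rho_n$ be the intensity of particles at time $t$ and position $u$. If
$$t^2\rho_n^4/n\to\infty,$$
then the point process $\{\rho_n(X^i_t-u)\}_{i\le n}$ converges in law to the sine process of density $1$. The same holds for a free system on $[-T,T]$ with arbitrary endpoints, if $t$ is replaced by $(T^2-t^2)/2T$ in the displayed condition.
\end{Th}

\noindent{\bf Example 1} (Invariance in space). Suppose that the law of a Gibbs ensemble is invariant under spatial shifts and has finite intensity at time $0$. The numbers of curves meeting $[-T,T]\times\{l\}$, $l\in\mathbb Z$, form a stationary sequence of finite variables. By the ergodic theorem, for large $R$ there are levels in $[R,2R]$ and in $[-2R,-R]$ met by a bounded number of curves. At time $0$ there are $O(R)$ curves between these levels. So $N_T(R)=O(R)$, and Theorem \ref{t.main} applies. This is a Brownian analogue of the uniqueness theorem of \cite{Sh}, in which invariance in time is a conclusion.

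\medskip\noindent{\bf Example 2} (Two groups). Start $n$ particles very close to $0$. Give half of them drifts very close to $-\sqrt n$, and the others drifts very close to $\sqrt n$. At $t=1$, $u=0$, the intensity is of order $n^{1/4}$ and the local limit is the Pearcey process \cite{BH,TW}. Hence the condition of Theorem \ref{t.finite} cannot be weakened to $\liminf t^2\rho_n^4/n>0$.

The intensity of the Pearcey process grows like $|x|^{1/3}$, so it lies exactly on the border of \eqref{growth}. To make it a formal counterexample to Theorem \ref{t.main} with $O$ in place of $o$, one needs its version with continuous Gibbsian paths. We neither construct nor use that version.

\medskip\noindent{\bf Example 3} (A top curve). By Theorem \ref{t.main}, no Gibbs ensemble with a top curve satisfies \eqref{growth}. The parabolic Airy line ensemble has $N_T(R)$ of order $R^{3/2}$. In particular, some growth condition is necessary.

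\section{Auxiliary results.}\label{s.aux}

\subsection{A switching lemma.}

The kernel \eqref{EM} is not symmetric, so bounds on correlation functions do not bound it directly. We dominate it by a positive kernel.

For points $P,Q$ of $(-T,T)\times\bbR$, consider non-intersecting paths which start at the points $(-T,x_i)$ and $P$, and end at the points $(T,y_j)$ and $Q$, in any pairing. Their total weight is the integral of the product of Karlin--McGregor determinants over the successive time intervals, with one particle inserted at $P$ and one removed at $Q$. Let $K^+(P,Q)$ be this weight divided by $\det\mathsf M$.

The proof below is the switching of paths in a superposition of two matchings, as in Kuo \cite{Kuo}.

\begin{Lemma}\label{l.switch}
For a free system, $|K(P,Q)|\le K^+(P,Q)$. Moreover, let $l\ge2$, $P_i=(t_i,u_i)$ and $P_{l+1}=P_1$. Then for bounded intervals $I_1,\ldots,I_l$,
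$$\int_{I_1\times\cdots\times I_l}\prod_{i=1}^lK^+(P_i,P_{i+1})\ud u_1\cdots{\rm d}u_l\le l^l\max_i\Exp N(t_i,I_i)^l,$$
where $N(t,I)$ is the number of particles in $I$ at time $t$.
\end{Lemma}

\proof
Replace the integrals over positions by finite Riemann sums. Each Gaussian transition matrix is totally positive, so it is the path matrix of a planar network with positive weights \cite{FZ}. Concatenating these networks gives a finite acyclic graph. Let $\mathcal Z$ be the set of vertex-disjoint path families from $\bfx$ to $\bfy$. Let $\mathcal Z(P,Q)$ be the corresponding set with an extra source $P$ and an extra sink $Q$. The number $-K(P,Q)\det\mathsf M$ is the determinant of $\mathsf M$ bordered by the row $P$ and the column $Q$. By the Lindstr\"om--Gessel--Viennot lemma it is a signed sum over $\mathcal Z(P,Q)$. This proves the first claim.

Split each vertex $v$ into an entrance $v^-$ and an exit $v^+$, joined by an edge of weight $1$. A path family corresponds to a matching which covers everything except the entrances of the sources and the exits of the sinks. Unused vertices take the edge $v^-v^+$.

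Let $P,Q,O$ be distinct. Superimpose matchings from $\mathcal Z(P,Q)$ and $\mathcal Z(Q,O)$. By parity, the alternating path from $Q^-$ ends at $P^-$ or at $O^+$. Exchange the two matchings along this path, and add the edge $Q^-Q^+$ to the one which misses both its ends. We get an element of $\mathcal Z(P,O)\times\mathcal Z$ with the same multiset of arcs. The map is injective, because the two cases are distinguished by which family visits $Q$.

The same exchange maps $\mathcal Z(P,Q)\times\mathcal Z(Q,P)$ into $\mathcal Z^2$; here we also add the edge $P^-P^+$. This map is injective too, because the cases are distinguished by which family visits $P$.

Composing these maps, for distinct $P_i$, gives a weight-preserving injection of $\prod_i\mathcal Z(P_i,P_{i+1})$ into the set of $l$-tuples from $\mathcal Z$ which together visit every $P_i$. Now sum over the $u_i$ and refine the grid. The integral is at most $\Exp\prod_iN^*(t_i,I_i)$, where $N^*$ counts the particles of $l$ independent copies of the system. H\"older's inequality completes the proof.
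\halmos

\subsection{Asymptotic behavior of the deformed GUE kernel.}

\begin{Prop}\label{p.gue}
Let $A$ be deterministic, and suppose that the spectrum of $H=A+\sqrt S\,\Xi$ satisfies
\begin{equation}\label{median}
\Prob\big(N([-R,R])\le\eta R^{4/3}\text{ for all }R\ge S^{3/2}\big)\ge1/2.
\end{equation}
Then there is $\rho_A\ge0$ such that the spectrum is determinantal with a kernel $\sigma_{\rho_A}(y-x)+o(1)$. The error tends to $0$ as $S\to\infty$ and $\eta\to0$, uniformly in $n$, $A$ and bounded $x,y$.
\end{Prop}

Let $S\alpha_1,\ldots,S\alpha_n$ be the eigenvalues of $A$. For $z=u+iv$ put
$$g(z)=Sz+\sum_i\frac1{z-\alpha_i},\qquad F(z)=\sum_i\frac1{|z-\alpha_i|^2},\qquad Q(z)=\sum_i\frac1{|z-\alpha_i|^4}.$$
Then $\Im g=v(S-F)$. Let $v(u)=\inf\{v\ge0:F(u+iv)\le S\}$, and let $\Gamma$ be the graph of this function. Biane \cite{Bi} showed that $g$ is an increasing homeomorphism from $\Gamma$ onto $\bbR$. Let $z_0=u_0+iv_0$ be the point of $\Gamma$ with $g(z_0)=0$.

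The first lemma is a form of the length bound for hyperbolically convex sets; see \cite{BF}.

\begin{Lemma}\label{l.length}
The length of $\Gamma$ over $[u_1,u_2]$ is at most $2(u_2-u_1+v(u_1)+v(u_2))$. Its length inside any disc of radius $r$ is at most $Cr$, with an absolute constant $C$.
\end{Lemma}

\proof
In the coordinates $(u,u^2+v^2)$ each $|z-\alpha_i|^2$ is affine, so the set $\{F\le S\}$ is convex. Hence $u^2+v(u)^2$ is convex. Let $\varphi$ be the slope angle of $\Gamma$ and $s$ the arc length. Where $v>0$, convexity means that ${\rm d}\varphi/{\rm d}s\ge-\cos\varphi/v$. Therefore
$$\frac{\rm d}{{\rm d}s}\Big(u+v\tan\frac\varphi2\Big)\ge1-\frac{\cos\varphi}{1+\cos\varphi}\ge\frac12 .$$
This gives the first claim. It also gives the second for discs whose centre $u_1+iv_1$ has $v_1\le2r$. On any other disc the map $(u,v)\mapsto(u,((u-u_1)^2+v^2)/v_1)$ is bi-Lipschitz with absolute constants, and it takes $\Gamma$ to a convex curve.
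\halmos

\begin{Lemma}\label{l.height}
Under \eqref{median} there is $\epsilon=o(1)$, $\epsilon\ge S^{-1/4}$, such that $F(u+ih(u))\le S/4$ for all $u$, where $h(u)=\epsilon(\sqrt S+|u-u_0|)$.
\end{Lemma}

\proof
We use Pastur's equation far from the real axis. We may assume that $A$ is diagonal and that $\eta\ge1/S$. Put $\epsilon_0=\eta^{1/4}$, and consider the points
$$w=x+iy,\qquad y=\epsilon_0(S^{3/2}+|x|)\ge S^{5/4}.$$
Let $\mathcal R=(H-w)^{-1}$, $G=\tr\mathcal R$, $\bar G=\Exp G$ and $\kappa=S\Im\bar G/y$. The Gaussian Poincar\'e inequality gives $\Var G\le\kappa/y^2$. On the event in \eqref{median}, a dyadic decomposition gives $S\Im G/y\le C\eta\epsilon_0^{-2}$. By Chebyshev's inequality $\kappa\le o(1)(1+\sqrt\kappa)$. So $\kappa=o(1)$, uniformly in $x$.

Put $z=w/S+\bar G$. Gaussian integration by parts gives
$$(\alpha_i-z)\Exp\mathcal R_{ii}=S^{-1}+\Exp[(G-\bar G)\mathcal R_{ii}].$$
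Divide by $\alpha_i-z$ and sum over $i$. Since $\sum_i\Exp|\mathcal R_{ii}|^2\le\kappa/S$, the Cauchy--Schwarz inequality gives
$$|g(z)-w|\le S\big(\Var G\cdot F(z)\kappa/S\big)^{1/2}=o(1)\,(F(z)/S)^{1/2}.$$
On the other hand $\Im(g(z)-w)=\kappa y-F(z)\Im z$, and $\Im z=(1+\kappa)y/S$. It follows that $F(z)=o(S)$ and $g(z)=w+o(1)$.

It remains to locate the points $z=z(x)$. Since $S|\bar G'(w)|\le\kappa$, the derivative of $\Re z(x)$ is $(1+o(1))/S$. Above $\Gamma$ we have $|g'|\le2S$. So at the point of $\Gamma$ directly below $z(x)$, the value of $g$ differs from $x$ by at most $4y$. Hence $u_0$ lies between the numbers $\Re z(\pm10\epsilon_0S^{3/2})$. Consequently $\Im z\le C\epsilon_0(\sqrt S+|\Re z-u_0|)$. As $F$ decreases with the height, we may take $\epsilon=C\epsilon_0$.
\halmos

\noindent{\it Proof of} Proposition \ref{p.gue}.
Let $f(z)=Sz^2/2+\sum\log(z-\alpha_i)$, so that $f'=g$. We use the double contour formula of \cite{BH,Jo}, with the contours used in \cite{Shc,CNV}. The variable $z$ runs over the vertical line through $u_0$, and $w$ over $\Gamma$ and its mirror image. The residue at $z=w$ gives the sine kernel. After conjugation by $e^{u_0x}$ the kernel is
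\begin{equation}\label{contour}
\sigma_{v_0/\pi}(y-x)+\frac1{(2\pi i)^2}\iint\frac{e^{f(z)-f(w)-y(z-u_0)+x(w-u_0)}}{z-w}\ud z\ud w .
\end{equation}
Put
$$U(v)=\Re f(z_0)-\Re f(u_0+iv),\qquad B(w)=\Re f(w)-\Re f(z_0).$$
The integral over $z$ is a Cauchy transform, so it belongs to the Hardy space $H^2$ on each side of the vertical line. By Lemma \ref{l.length}, arc length on the $w$-contour is a Carleson measure for these half-planes. By Carleson's embedding theorem \cite[Ch.~II]{Ga}, the double integral is at most
\begin{equation}\label{carleson}
C\Big(\int_{\bbR}e^{-2U(v)}\ud v\Big)^{1/2}\Big(\int_\Gamma e^{-2B(w)+2|x||\Re w-u_0|}\,|{\rm d}w|\Big)^{1/2}.
\end{equation}
We show that the first factor tends to $0$ and that the second is bounded.

Let $|u-u_0|\le\sqrt S$ and $M=1/(16\epsilon^2)\to\infty$. If $F(z)\ge S/2$, then Lemma \ref{l.height} gives
\begin{equation}\label{Q}
Q(z)\ge\sum_i\frac1{|z-\alpha_i|^2\,|u+ih(u)-\alpha_i|^2}\ge\frac{F(z)-F(u+ih(u))}{h(u)^2}\ge M.
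\end{equation}
We have $U'(v)=v(S-F)$ and $\partial F/\partial(v^2)=-Q$. So \eqref{Q} gives
$$U(v)\ge c\min\big(S|v^2-v_0^2|,\,M(v^2-v_0^2)^2\big),$$
and the first factor of \eqref{carleson} tends to $0$.

Along $\Gamma$ we have ${\rm d}B=g\ud u$, so $B$ increases as we move away from $z_0$. We claim that it increases by at least $c\min(S,M)$ on each arc of length $1$ which lies on one side of $z_0$ and in $|u-u_0|\le\sqrt S$.

Suppose first that the arc has a point with $v\ge1/50$. On $\Gamma$, where $v>0$, the identity $F=S$ gives
$$g'=2iv\sum_i\frac1{(z-\alpha_i)^2(\bar z-\alpha_i)},\qquad\Re g'=2v^2Q,\qquad\Big|g''-\frac{g'}{iv}\Big|\le4vQ.$$
Hence $|g''|\le3|g'|/v$. So there is a subarc of length $1/100$ on which $\Re g'\ge cM$ and $|g'|$ varies by a bounded factor. Since $g$ is real on $\Gamma$, we have $|{\rm d}g|=|g'|\ud s$ and $|{\rm d}u|=(\Re g'/|g'|)\ud s$. Integrating twice, we see that $B$ increases by at least $cM$.

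Suppose now that $v<1/50$ on the whole arc. By Lemma \ref{l.length}, each half of the arc has horizontal extent at least $1/5$. Let $z_1,z_2$ be the ends of the half nearer to $z_0$. Taking the real part of $(g(z_2)-g(\bar z_1))/(z_2-\bar z_1)$, we get
$$\frac{(g(z_2)-g(z_1))(u_2-u_1)}{|z_2-\bar z_1|^2}
=\frac{S-F(z_1)}2+\frac{S-F(z_2)}2+\frac12\sum_i\frac{|z_2-z_1|^2}{|z_1-\alpha_i|^2|z_2-\alpha_i|^2}.$$
All three terms are nonnegative. If $F(z_1)<S/2$, the first is at least $S/4$. Otherwise the third is at least $cM$ by \eqref{Q}, because $|z_2-\alpha_i|\le2|u_1+ih(u_1)-\alpha_i|$. Thus $|g|\ge c\min(S,M)$ on the other half of the arc, and the claim follows.

The claim bounds the part $|u-u_0|\le\sqrt S-1$ of the second integral in \eqref{carleson}. Since $B$ is convex in $u$, the claim also gives $B\ge c\min(S,M)(|u-u_0|-1)$ everywhere. For $r\ge\sqrt S-1$, the length of $\Gamma$ over $|u-u_0|\le r$ is at most $Cr$, by Lemmas \ref{l.length} and \ref{l.height}. So the remaining part tends to $0$. The proposition holds with $\rho_A=v_0/\pi$.
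\halmos

\section{Proof of the theorems.}\label{s.proof}

We first identify the law at one time. Then we recover the law of the whole ensemble from the heat equations \eqref{heat}.

\subsection{Asymptotic behavior at a fixed time.}

\begin{Lemma}\label{l.fixed}
Consider a sequence of point processes of the form \eqref{slice}, with $S\to\infty$. Suppose that $N([0,1])$ is tight, and that for some $\eta\to0$ the event in \eqref{median} has probability tending to $1$. Then each subsequence has a further subsequence converging to a sine process of non-random density. The moments of the counts $N(I)$ converge as well.
\end{Lemma}

\proof
Use Proposition \ref{p.slice}(i). With probability tending to $1$, the matrix $A$ satisfies \eqref{median}. Given such an $A$, Proposition \ref{p.gue} shows that $N([0,1])$ has mean $\rho_A+o(1)$ and variance at most $\rho_A+o(1)$. Hence $\rho_A$ is tight, and along a subsequence the process converges to a mixture of sine processes with a random density $\rho$. By Proposition \ref{p.slice}(ii) the moments converge, and in the limit
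$$|I|^2\Var\rho\le\Var N(I)\le\Exp N(I)=|I|\,\Exp\rho<\infty$$
for every bounded interval $I$. Thus $\Var\rho=0$.
\halmos

\noindent{\it Proof of} Theorem \ref{t.finite}.
The rescaled process has the form \eqref{slice} with $S=t\rho_n^2$. Put $\eta=n/S^2$. Then $\eta\to0$ and $S\to\infty$. The event in \eqref{median} is certain, because there are only $\eta S^2$ particles. So Proposition \ref{p.gue} applies to every $A$. The intensity at $0$ equals $1$. Hence $\Exp\rho_A\to1$ and $\Exp N([0,1])\to1$, and Lemma \ref{l.fixed} gives the result. The proof for a free system is the same.
\halmos

\subsection{Proof of Theorem \ref{t.main}.}

Take $\mu=\Prob(\cdot\,|\mathcal T)$ and the free systems of Proposition \ref{p.free}, with kernels $K_j$, $\tilde K_j$, $K^+_j$. The event that the ensemble is empty belongs to $\mathcal T$, and corresponds to $\rho=0$. So we assume that it is $\mu$-almost surely nonempty. By Proposition \ref{p.slice}(ii) and local convergence, all moments of $N(t,I)$ are bounded uniformly in $j$, and locally uniformly in $t$ and $I$. By \eqref{unif} and Lemma \ref{l.fixed}, at each time $t$ the law $\mu$ gives a sine process, of some density $\rho(t)>0$.

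\medskip\emph{Step 1. The kernels have a limit.} Fix $b\ge1$. We claim that there is $c>0$ such that, for large $j$,
\begin{equation}\label{lower}
K^+_j(P,O)\ge c,\quad K_j^+(O,P)\ge c\qquad\text{for }P\in[-b,b]^2,\ O\in\{b+1\}\times[0,1].
\end{equation}
Consider two events. In the first, no curve meets the box $[-b-2,b+2]^2$. In the second, exactly one curve meets the box; this curve stays in $(-b-2,b+2)$ for $|t|\le b+2$, and lies in $(-1,1)$ at the times $\pm(b+2)$. Both events are open. Both have positive $\mu$-probability, as we see by resampling sufficiently many curves on a longer interval. So their $\Prob_j$-probabilities are bounded below for large $j$.

On the first event we may add any path from $P$ to $O$ inside the box. This gives the first bound in \eqref{lower}. On the second event, given its endpoints and the other curves, the single curve is a Brownian bridge conditioned to stay in the box. So the density for one curve to pass through both $P$ and $O$ is bounded below. Deleting its piece between these points gives a family counted by $K_j^+(O,P)$, and the deleted pieces have total weight at most $1$. This gives the second bound.

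Apply Lemma \ref{l.switch} to the cycle $P,Q,O$. By \eqref{lower}, the integral of $|K_j(s,x;t,y)|$ over $x,y\in[-b,b]$ is bounded, uniformly in large $j$ and in $s,t\in[-b,b]$. So $\tilde K_j$ is bounded in $L^1_{\rm loc}(\bbR^4)$. By \eqref{heat} and interior estimates for the heat equation, a subsequence converges locally uniformly with all derivatives. The limit $\tilde K$ satisfies \eqref{heat} on $\bbR^4$, and is therefore real analytic in $x$ and in $y$. The law $\mu$ is determinantal with the kernel $K=\tilde K-\mathbf 1_{s<t}\,p_{t-s}$.

\medskip\emph{Step 2. Equal times.} Near the diagonal $x=y$ write
$$\tilde K(t,x;t,y)=\sigma(y-x)\,r(x,y),\qquad\sigma=\sigma_{\rho(t)}.$$
The correlation functions of orders one and two give $r(x,x)=1$ and $r(x,y)r(y,x)=1$. That of order three gives $q+q^{-1}=2$, where $q=r(x,y)r(y,x')r(x',x)$. So $q=1$. Hence $r(x,y)=\exp\int_x^y\beta(t,u)\ud u$ for a smooth real function $\beta$ on $\bbR^2$.

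By \eqref{heat}, the function $\tilde K(t,x;t,y)$ is annihilated by $\partial_t-\frac12(\partial_y^2-\partial_x^2)$. Writing a prime for the spatial derivative, we get
\begin{equation}\label{gauge}
\frac{\partial_t\sigma}\sigma+\int_x^y\partial_t\beta
=\frac{\sigma'}\sigma\big(\beta(y)-\beta(x)\big)+\frac{\beta'(y)+\beta'(x)}2+\frac{\beta(y)^2-\beta(x)^2}2 .
\end{equation}
For $x=y$ this says that $\beta'=\dot\rho/\rho=:\lambda(t)$. So $\beta=\lambda(t)x-a(t)$ for some function $a$. Since $\partial_t\sigma(z)=\lambda(\sigma(z)+z\sigma'(z))$, equation \eqref{gauge} reduces to $\partial_t\beta=\beta\beta'$, that is,
$$\dot\lambda=\lambda^2,\qquad\dot a=\lambda a.$$
The only solution of the first equation which exists for all $t\in\bbR$ is $\lambda=0$. Thus $\rho$ and $a$ are constant. By analyticity, for all $t,x,y$,
\begin{equation}\label{equal}
\tilde K(t,x;t,y)=e^{-a(y-x)}\sigma_\rho(y-x).
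\end{equation}

\medskip\emph{Step 3. Different times.} Let $s,t\in[-b,b]$. Apply Lemma \ref{l.switch} to the cycle $(s,x)$, $(t,y)$, $(t,y')$, $O$, where $x\in[-b,b]$, $y\in[l,l+1]$ and $y'\in[0,1]$. Use \eqref{lower} for the two factors containing $O$, and let $j\to\infty$. The moments of the sine process do not depend on $l$, so
$$\iiint|K(s,x;t,y)|\,|K(t,y;t,y')|\ud x\ud y\ud y'\le C_b .$$
By \eqref{equal}, the integral of the second factor over $y'$ is at least $e^{-C(1+|l|)}$. Hence, for a test function $\phi$ supported in $[-b,b]$, the function
$$(t,y)\mapsto\int\phi(x)\tilde K(s,x;t,y)\ud x$$
grows at most exponentially in $y$, locally uniformly in $t$. It solves the heat equation, and its values at $t=s$ are given by \eqref{equal}. In this growth class the heat equation has both forward and backward uniqueness. Therefore
$$\tilde K(s,x;t,y)=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}e^{(i\xi-a)(y-x)+(i\xi-a)^2(t-s)/2}\ud\xi .$$
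It follows that $K=e^{-a(y-x)+a^2(t-s)/2}K_{\rho,a}$. The exponential factor cancels in every correlation function. The numbers $\rho$ and $a$ are determined by $\mu$, so they are $\mathcal T$-measurable.
\halmos

\end{document}
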